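\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}

\begin{document}
\title{On the stability of liquid--vapor mixtures for three-dimensional
viscous compressible flows with van der Waals pressure and vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We consider the compressible Navier--Stokes
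equations on the three-dimensional torus with a non-monotone pressure, such
as that of van der Waals. Their steady states are mixtures of phases
occupying arbitrary measurable sets. At every positive non-critical
pressure, we prove that a mixture is nonlinearly stable if and only if it
contains no spinodal phase. Neither the Maxwell rule nor any regularity of
the interfaces is required. The perturbations have small energy, but may
have large oscillations, take spinodal values and contain vacuum. The
perturbed flow exists globally and converges strongly to a single nearby
mixture. For the van der Waals law we also treat global strong solutions of
arbitrary size whose density stays away from close packing. Their pressure
always converges, and their density converges strongly when the limit is
non-degenerate.

\section{Introduction}

A viscous compressible fluid kept at constant temperature in the periodic
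box $\T=\mathbb R^3/\mathbb Z^3$ obeys
\begin{align}
\rho_t+\dv(\rho u)&=0,\label{mass}\\
(\rho u)_t+\dv(\rho u\otimes u)+\na P(\rho)&=Lu\triangleq
\mu\Delta u+(\mu+\lambda)\na\dv u.\label{mom}
\end{align}
Here $\rho\ge0$ is the density, $u$ is the velocity, $\mu>0$ and
$2\mu+3\lambda\ge0$. We prescribe
\begin{equation}\label{data}
(\rho,u)(x,0)=(\rho_0,u_0)(x),\qquad \int_{\T}\rho_0u_0\,dx=0,
\end{equation}
where the last condition only fixes a Galilean frame. For some
$\rho_m\in(0,\infty]$, the pressure satisfies
\begin{equation}\label{Pcond}
P\in C^1([0,\rho_m))\cap C^\infty((0,\rho_m)),\qquad P(0)=0,\qquad
\lim_{\rho\to\rho_m}P(\rho)=+\infty .
\end{equation}
It need not be monotone. The main example is the van der Waals law
\begin{equation}\label{vdw}
P(\rho)=\frac{\theta\rho}{1-b\rho}-a\rho^2,\qquad a,b,\theta>0,\qquad
\rho_m=1/b .
\end{equation}
Below the critical temperature $\theta_c=8a/(27b)$, its graph has two
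increasing branches, vapor and liquid, joined by a decreasing one, the
spinodal branch. Liquid and vapor at equal pressure can be arranged in any
pattern to form a state of rest. One would like to know which of these
states are stable, and whether a flow settles down to one of them.

In one space dimension these questions are classical. Andrews and Ball
\cite{AB} described the large-time behavior by Young measures. Pego
\cite{Pe} proved strong convergence and characterized the stable states,
which may be discontinuous and need not minimize the energy. Hoff and Khodja
\cite{HK} proved the stability of coexisting phases for van der Waals
fluids. Recent results, still in one dimension, include
\cite{HMSW,CPSW} and the stability theorem of Chen, He, Niu, Peng and Shi
\cite{CHNPS} for periodic two-phase states. Convergence is delicate even
when inertia is neglected \cite{NP,BS}: for that model, Park and Pego
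\cite{PP} found constitutive laws for which it fails.

In several dimensions, Feireisl \cite{Fe} and Bresch and Jabin \cite{BJ}
extended Lions' existence theory \cite{Li} to non-monotone pressures. These
works do not address the stability of mixtures. The small-energy theory of
Hoff \cite{Ho95} and Huang, Li and Xin \cite{HLX} concerns a single phase,
in which jumps of the density decay in time \cite{Ho02}. Li, Zhang and Zhao
\cite{LZZ} carried that theory over to steady densities of large variation,
produced by a potential force, with an increasing pressure. Persistent jumps
have been treated as free boundaries between two different fluids, for
smooth and nearly flat interfaces \cite{JTW}. To our knowledge, the
stability of phase mixtures for \eqref{mass}--\eqref{mom} has remained open
in dimensions higher than one. The purpose of this paper is to settle it on
$\T$.

We write $\int g=\int_{\T}g\,dx=\bar g$ and $\|g\|_r=\|g\|_{L^r(\T)}$. We
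also set
\[
\nu=2\mu+\lambda,\qquad \dot g=g_t+u\cdot\na g,\qquad \omega=\curl u,\qquad
K(\rho)=\rho P'(\rho).
\]

A pair $(\rho_s,0)$ is a steady state exactly when $P(\rho_s)$ equals a
constant $p_*$ almost everywhere. We call a value $p_*$ of $P$ a
\emph{regular pressure} if $p_*\ne0$ and $P'\neq0$ on $P^{-1}(p_*)$. In that
case $P^{-1}(p_*)$ is finite, and it splits into
\[
\cS=\{s:\ P(s)=p_*,\ P'(s)>0\},\qquad \cU=\{s:\ P(s)=p_*,\ P'(s)<0\}.
\]
The size of a perturbation of $(\rho_s,0)$ is measured by
\begin{equation}\label{C0}
C_0\triangleq\int\big(\rho_0|u_0|^2+|\rho_0-\rho_s|^2\big).
\end{equation}

\begin{defn}
A weak solution is a pair with $0\le\rho\le{\rm const}<\rho_m$ and
$u\in L^\infty(0,\infty;H^1)$ which satisfies \eqref{mass}--\eqref{mom} in
distributions, with initial values $\rho_0$ and $\rho_0u_0$. A strong
solution on $[0,T]$ is a solution with $0<\rho<\rho_m$ and
\[
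\rho\in C([0,T];W^{1,6}),\quad u\in C([0,T];H^2)\cap L^2(0,T;W^{2,6}),\quad
u_t\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1).
\]
The data are called strong if $\rho_0\in W^{1,6}$, $0<\rho_0<\rho_m$ and
$u_0\in H^2$.
\end{defn}

Our main result says that every mixture of phases from $\cS$ is stable.

\begin{thm}\label{thm1}
Assume \eqref{Pcond}. Let $p_*>0$ be a regular pressure, let $M>0$, and let
$\max\cS<\tilde\rho<\hat\rho<\rho_m$. There are constants $\ve,C>0$,
depending only on $\mu,\lambda,P,p_*,M,\tilde\rho,\hat\rho$, with the
following property. Let $\rho_s:\T\to\cS$ be measurable, and suppose that
\begin{equation}\label{hyp}
0\le\rho_0\le\tilde\rho,\qquad u_0\in H^1,\qquad \|\na u_0\|_2^2\le M,
\end{equation}
and $C_0\le\ve$. Then \eqref{mass}--\eqref{data} has a global weak solution
with $0\le\rho\le\hat\rho$, which is strong if the data are strong, and for
which the following statements hold.

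{\rm(i)} The flow stays near equilibrium and has finite length:
\begin{equation}\label{est}
\begin{split}
&\sup_{t\ge0}\big(\|\sqrt\rho u\|_2+\|P(\rho)-p_*\|_2
+\|\dist(\rho,\cS)\|_2\big)\\
&\qquad+\int_0^\infty\big(\|u\|_1+\|\dv u\|_1+\|\omega\|_1\big)dt
\le CC_0^{1/2}.
\end{split}
\end{equation}

{\rm(ii)} There are a function $\rho_\infty$ and a constant $p_\infty$ such
that $P(\rho_\infty)=p_\infty$ a.e.\ and
\begin{equation}\label{conv}
\lim_{t\to\infty}\big(\|\rho(t)-\rho_\infty\|_r+\|u(t)\|_{H^1}\big)=0,
\qquad 1\le r<\infty .
\end{equation}

{\rm(iii)} One has $\sup_{t\ge0}\|\rho(t)-\rho_s\|_1\le\varpi(C_0)$. The
function $\varpi$ depends only on $\rho_s$ and the parameters above, and
$\varpi(s)\to0$ as $s\to0$.

{\rm(iv)} If $\dist(\rho_0,\cU)\ge d_0>0$ a.e., and $\ve,C$ are allowed to
depend on $d_0$, then $P'(\rho_\infty)>0$ a.e.\ and
$\|u(t)\|_{H^1}+\|P(\rho(t))-p_\infty\|_2\le Ce^{-t/C}$.
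\end{thm}

\begin{re}
The constants $\ve$ and $C$ do not depend on $\rho_s$, so the phases may be
mixed arbitrarily finely. The pressure $p_*$ need not be the Maxwell
pressure. Thus metastable mixtures, which do not minimize the energy, are
stable even against large perturbations on small sets. We make no claim of
uniqueness for data that are not strong.
\end{re}

\begin{re}
Suppose that $\rho_s$ is not constant, and take strong data with $C_0$ small
enough. By {\rm(iii)}, $\rho_\infty$ is a non-constant function with
finitely many values. Hence the global strong solution forms sharp
interfaces in infinite time: $\|\na\rho(t)\|_r\to\infty$ for each $r>1$.
Such a solution takes spinodal values at all times, so {\rm(iv)} does not
apply to it, while {\rm(ii)} does.
\end{re}

The restriction to $\cS$ cannot be removed.

\begin{thm}\label{thm2}
Assume \eqref{Pcond}, and let $p_*$ and $\tilde\rho$ be as in Theorem
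\ref{thm1}. Let $\rho_s:\T\to\cS\cup\cU$ be measurable, with
$|\{\rho_s\in\cU\}|>0$. Then there is $\ve_0>0$ with the following property.
There are smooth data $(\rho_0,0)$, with $0<\rho_0\le\tilde\rho$ and $C_0$
arbitrarily small, whose strong solution satisfies
$\|\rho(t)-\rho_s\|_1>\ve_0$ at some time.
\end{thm}

The last theorem concerns flows that need not start near a stable state.

\begin{thm}\label{thm3}
Let $P$ be the van der Waals pressure \eqref{vdw}.

{\rm(i)} Let $(\rho,u)$ be a global strong solution of
\eqref{mass}--\eqref{data} with $\sup_{x,t}\rho<1/b$. Then there is a
constant $p_\infty$ such that
$\|u(t)\|_{H^1}+\|P(\rho(t))-p_\infty\|_2\to0$ as $t\to\infty$. Along almost
every particle path, $\rho$ tends to a positive root of $P=p_\infty$.

{\rm(ii)} Let $m(s)$ be the mass of the particles whose density tends to the
root $s$. If $p_\infty$ is a regular pressure and
\begin{equation}\label{nondeg}
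\sum_{P(s)=p_\infty}\frac{m(s)}{s^2P'(s)}\ne0,
\end{equation}
then \eqref{conv} holds for some $\rho_\infty$ with
$P(\rho_\infty)=p_\infty$ a.e.

{\rm(iii)} Let $\rho_c=1/(3b)<\tilde\rho<1/b$ and $M>0$. There is $\ve>0$,
independent of $\theta$, such that strong data satisfying \eqref{hyp} and
\[
|\theta-\theta_c|+\int\big(\rho_0|u_0|^2+|\rho_0-\rho_c|^2\big)\le\ve
\]
generate a solution as in {\rm(i)}.
\end{thm}

\begin{re}
The sum in \eqref{nondeg} is the compressibility of the limiting mixture. It
is positive if no mass ends in the spinodal phase. We do not know whether
$\rho(t)$ converges strongly in the degenerate cases left out of
{\rm(ii)}. Since $P'(\rho_c)<0$ for $\theta<\theta_c$, part {\rm(iii)}
includes spinodal decomposition from an unstable uniform state.
\end{re}

Let us describe the proofs. The starting point is the method of Li, Zhang
and Zhao \cite{LZZ}, which builds on \cite{Ho95,HLX}. They measure the
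energy from a non-constant steady density $\rho_s$, estimate the effective
viscous flux $\nu\dv u-(P(\rho)-P(\rho_s))$ with time weights, and bound the
density along particle paths by Zlotnik's inequality \cite{Zl}. This flux
asks for very little regularity of $\rho_s$. Here it asks for none, because
$P(\rho_s)$ is constant. We let $\rho_s$ move with the fluid and apply
Zlotnik's argument on both sides of each phase. All but a small mass of
particles are then trapped in their own wells, as in Pego's one-dimensional
analysis \cite{Pe}. This makes up for the lack of convexity of the energy
and gives global existence.

The main difficulty is convergence. In one dimension the particles keep
their order, so convergence along particle paths fixes the final pattern. In
three dimensions the phases could drift forever or become infinitely mixed,
and the energy bound $\|\na u\|_2\in L^2(0,\infty)$ excludes neither.
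Moreover, particles may leave the spinodal phase arbitrarily late. If a mass
$m_n$ leaves during the $n$th unit of time, one expects $\|\na u\|_2$ to be
of order $m_n^{1/2}$, which need not be summable.

We therefore split the pressure in two. The part created by such particles
is estimated in $L^1$, where its size is $m_n$. The remainder solves a
damped acoustic system whose forcing is also of size $m_n$, and it is
estimated in $L^2$. This yields $\dv u,\omega\in L^1(\T\times(0,\infty))$;
see Proposition \ref{length}. That bound does not control $\na u$ in $L^1$.
It does exclude infinite mixing, by the logarithmic functional of Crippa and
De Lellis \cite{CD}, used as in Bouchut and Crippa \cite{BC}.

Section 2 collects the tools. Sections 3 and 4 contain the estimates that
give global strong solutions. The length of the trajectories is bounded in
Section 5, and the theorems are proved in Section 6.

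\section{Auxiliary lemmas}

Local existence does not use the sign of $P'$. See \cite{CCK}, where any
$C^1$ pressure is allowed; the periodic case is handled in the same way.

\begin{lem}\label{local}
Strong data generate a unique local strong solution. It can be continued as
long as $\|\rho\|_{W^{1,6}}+\|u\|_{H^2}$ stays bounded and $\rho$ stays in a
compact subset of $(0,\rho_m)$.
\end{lem}

The next lemma is a two-sided form of Zlotnik's argument \cite{Zl}.

\begin{lem}\label{barrier}
Let $p\in\mathbb R$ and $0<\alpha_1<\alpha_2<\rho_m$, and let
\[
0<\delta<\min\Big\{\nu\ln(\alpha_2/\alpha_1),\
\min_{[\alpha_1,\alpha_2]}|P-p|\Big\}.
\]
Suppose that $y>0$ is absolutely continuous and that
\[
\nu(\ln y)'=p-P(y)+e(t),\qquad
\int_{t_1}^{t_2}|e|\,dt\le\delta(1+t_2-t_1)\quad\text{for all }t_1<t_2 .
\]
Then $y$ cannot cross $[\alpha_1,\alpha_2]$ upward if $P>p$ there, and it
cannot cross it downward if $P<p$ there.
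\end{lem}

\begin{proof}
An upward crossing gives times $t_1<t_2$ with $y(t_i)=\alpha_i$ and
$y\in[\alpha_1,\alpha_2]$ in between. If $P>p$, integration gives
$\nu\ln(\alpha_2/\alpha_1)\le-\delta(t_2-t_1)+\delta(1+t_2-t_1)=\delta$,
which is false. The other case is symmetric.
\end{proof}

From here to the end of Section 5, $(\rho,u)$ is a strong solution with
\begin{equation}\label{stand}
\int\rho u=0,\qquad \int\rho\ge m_*>0,\qquad \rho\le\hat\rho<\rho_m .
\end{equation}
In this section $C$ depends only on $\mu,\lambda,m_*,\hat\rho$ and
$\|P\|_{C^1([0,\hat\rho])}$. Define
\[
q=P-\bar P,\quad F=\nu\dv u-q,\quad N=\|\na u\|_2^2+\|q\|_2^2,\quad
\ell=\|\dv u\|_1+\|\omega\|_1 .
\]
The effective viscous flux $F$ has mean zero. By \eqref{mass}, for any
constant $p$,
\begin{equation}\label{ode}
\nu(\ln\rho)^{\displaystyle\cdot}=p-P(\rho)+(\bar P-p-F),\qquad
\dot P=-K\dv u,\qquad \bar P'=\int(P-K)\dv u .
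\end{equation}
The flow of $u$ is bi-Lipschitz at finite times. Hence
$\frac d{dt}\int g=\int(\dot g+g\dv u)$ for bounded measurable $g$ that are
absolutely continuous along particle paths, with $\dot g$ integrable. No
spatial regularity of $g$ is needed.

Poincar\'e's inequality and \eqref{stand} give
\begin{equation}\label{poin}
\|v\|_6\le C\Big(\|\na v\|_2+\Big|\int\rho v\Big|\Big),\qquad v\in H^1 .
\end{equation}
The last term vanishes for $v=u$ and for $v=\dot u$. Equation \eqref{mom}
implies $\Delta F=\dv(\rho\dot u)$ and $\mu\Delta\omega=\curl(\rho\dot u)$.
Thus, for $2\le r\le6$,
\begin{equation}\label{ell}
\|F\|_{W^{1,r}}+\|\omega\|_{W^{1,r}}\le C\|\rho\dot u\|_r,\qquad
\|\na u\|_r\le C\big(\|F\|_r+\|\omega\|_r+\|q\|_r\big).
\end{equation}

Let $\B g=\na\Delta^{-1}(g-\bar g)$. Testing with $\B g$ is the usual way to
recover the dissipation of the pressure. We need it with an $L^1$ norm of
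$\dot g$.

\begin{lem}\label{bog}
Let $g$ be bounded, with $\dot g\in L^2_{x,t}$. Then
\begin{equation}\label{B1}
\|(\B g)^{\displaystyle\cdot}\|_{6/5}\le
C\|\dot g\|_1+C\|\na u\|_2\|g-\bar g\|_2 .
\end{equation}
If also $\rho\dot w+\na g=Lw+h$, with $w\in L^2_tH^1$ and
$w_t,h\in L^2_{x,t}$, then
\begin{equation}\label{B2}
\frac12\|g-\bar g\|_2^2\le\frac d{dt}\int\rho w\cdot\B g
+C\big(\|\na w\|_2^2+\|h\|_{6/5}^2
+\|w\|_6\|(\B g)^{\displaystyle\cdot}\|_{6/5}\big).
\end{equation}
In particular, for $t_1<t_2$,
\begin{equation}\label{B3}
\int_{t_1}^{t_2}N\,dt\le C\int_{t_1}^{t_2}\|\na u\|_2^2\,dt
+C\sum_{i=1,2}\|\sqrt\rho u(t_i)\|_2\|q(t_i)\|_2 .
\end{equation}
\end{lem}

\begin{proof}
With $\tilde g=g-\bar g$ we have
\[
(\B g)^{\displaystyle\cdot}=\B(\dot g+\tilde g\dv u)-\B\dv(\tilde gu)
+u\cdot\na\B g .
\]
The operator $\B$ maps $L^1$ into $L^{6/5}$. The last two terms are bounded
in $L^{3/2}$ by $C\|u\|_6\|\tilde g\|_2$. This proves \eqref{B1}. Since
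$L\B g=\nu\na g$, testing the equation for $w$ with $\B g$ gives
\[
\|\tilde g\|_2^2=\frac d{dt}\int\rho w\cdot\B g
-\int\rho w\cdot(\B g)^{\displaystyle\cdot}
+\nu\int\tilde g\dv w-\int h\cdot\B g .
\]
Now \eqref{B2} follows from $\|\B g\|_6\le C\|\tilde g\|_2$. To get
\eqref{B3}, take $(w,g,h)=(u,P,0)$ and use $|q|\le C$ and
$\|\dot P\|_1\le C\|\na u\|_2$.
\end{proof}

The last lemma shows that a flow of small length cannot mix the phases. The
functional in its proof comes from \cite{CD,BC}. Let $j_r$ be a standard
mollifier supported in the ball of radius $r$.

\begin{lem}\label{mix}
One has $\|u\|_1\le C\ell$. Let $t_1\le t_2$ and
$\Lambda=\int_{t_1}^{t_2}\ell\,dt$, and assume $|\bar P(t_2)|\ge p_0>0$.
Then, for $g\in C^1(\T)$ and $0<r<1/4$, with $C$ depending also on $p_0$,
\begin{align}
\|j_r*(\rho(t_2)-\rho(t_1))\|_1&\le Cr^{-1}\Lambda,\label{mix1}\\
\|\rho(t_2)-j_r*\rho(t_2)\|_1&\le C\Big(\Lambda+\|q(t_2)\|_2^2
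+\|\rho(t_1)-g\|_1+r^{1/2}\|\na g\|_\infty+\frac1{|\ln r|}\Big).\label{mix2}
\end{align}
Consequently, $\rho(t)$ converges in $L^1$ as $t\to\infty$ if
$\ell\in L^1(0,\infty)$, $\|q(t)\|_2\to0$ and $\liminf|\bar P(t)|>0$.
\end{lem}

\begin{proof}
We have $u-\bar u=\Gamma*(\dv u,\omega)$, where the periodic kernel
satisfies $|\Gamma(z)|\le C|z|^{-2}$ and $|\na\Gamma(z)|\le C|z|^{-3}$. In
kernel bounds, $|\cdot|$ denotes the distance to $0$ in $\T$. Since
$\bar u\int\rho=-\int\rho(u-\bar u)$, we get $\|u\|_1\le C\ell$. Then
\eqref{mix1} follows from \eqref{mass}.

If $z$ is at least as close to $x$ as to $y$, then
\[
|\Gamma(x-z)-\Gamma(y-z)|\le C\min\{|x-z|^{-2},\,|x-y||x-z|^{-3}\}.
\]
Put $k_s(z)=|z|^{-2}(|z|+s)^{-1}$ and $H_s=k_s*(|\dv u|+|\omega|)$. For
$0<s<1/4$ we obtain
\begin{equation}\label{ker}
\frac{|u(x)-u(y)|}{|x-y|+s}\le C\big(H_s(x)+H_s(y)\big),\qquad
\|k_s\|_1\le C|\ln s| .
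\end{equation}

Fix $0<|h|\le r$, and write $\varrho=\rho(\cdot,t_2)$ and
$\varrho_h=\varrho(\cdot+h)$. Let $X_t(x)\in\mathbb R^3$ be the position at
time $t$ of the particle which is at $x$ at time $t_2$. Set
\[
A(t)=\int\varrho\varrho_h\ln\Big(1+\frac{|X_t(x+h)-X_t(x)|}{|h|}\Big).
\]
The map $X_t$ sends $\varrho\,dx$ to $\rho(t)\,dx\le\hat\rho\,dx$. Hence
\eqref{ker} with $s=|h|$ gives $|A'|\le C|\ln|h||\,\ell$. Also
$A(t_2)\le C$. By Chebyshev's inequality, the set
$E=\{x:|X_{t_1}(x+h)-X_{t_1}(x)|>|h|^{1/2}\}$ satisfies
\[
\int_E\varrho\varrho_h\le C\big(\Lambda+|\ln r|^{-1}\big).
\]
From $\dot\rho=-\rho\dv u$ we get
$\int\varrho\,|\varrho-g\circ X_{t_1}|\le C(\Lambda+\|\rho(t_1)-g\|_1)$.
Outside $E$, the values of $g\circ X_{t_1}$ at $x$ and $x+h$ differ by at
most $r^{1/2}\|\na g\|_\infty$. So
$\int\varrho\varrho_h|\varrho-\varrho_h|$ is bounded by the right side of
\eqref{mix2}.

To remove the weight, choose $\underline\rho>0$ with $|P|\le p_0/2$ on
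$[0,\underline\rho]$. Then
\begin{equation}\label{low}
|\{\varrho<\underline\rho\}|\le C\|q(t_2)\|_2^2 .
\end{equation}
Hence $\|\varrho-\varrho_h\|_1$ obeys the same bound, and averaging in $h$
gives \eqref{mix2}.

For the last assertion, let first $t_2\to\infty$ in \eqref{mix2}, then
$r\to0$, then $g\to\rho(t_1)$ in $L^1$, and finally $t_1\to\infty$. We find
\[
\lim_{r\to0}\limsup_{t\to\infty}\|\rho(t)-j_r*\rho(t)\|_1=0 .
\]
By \eqref{mix1}, $j_r*\rho(t)$ is Cauchy in $L^1$ for each $r$. Hence so is
$\rho(t)$.
\end{proof}

\section{Time-independent a priori estimates}

Take strong data satisfying the assumptions of Theorem \ref{thm1}. For small
$C_0$ we may use $m_*=\frac12\min\cS$. Fix $d>0$ such that, for each
$s\in\cS$, the interval $[s-3d,s+3d]$ lies in $(0,\tilde\rho)$ and $P'>0$ on
it. Let $\rho_*$ be the steady density carried by the flow:
\[
\dot\rho_*=0,\qquad \rho_*(\cdot,0)=\rho_s .
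\]
Call a particle \emph{good} if $|\rho_0-\rho_s|\le d$ at its initial
position. The aim of this section is the following statement.

\begin{pro}\label{boot}
There is $\ve>0$, with the dependence stated in Theorem \ref{thm1}, such
that if $C_0\le\ve$ and
\begin{equation}\label{b1}
\rho\le\hat\rho\ \text{ everywhere},\qquad
|\rho-\rho_*|\le3d\ \text{ on good particles}
\end{equation}
for $0\le t\le T$, then on the same interval
\begin{equation}\label{b2}
\rho\le\tfrac12(\tilde\rho+\hat\rho)\ \text{ everywhere},\qquad
|\rho-\rho_*|\le2d\ \text{ on good particles}.
\end{equation}
\end{pro}

The proof rests on two lemmas. No constant in this section depends on $T$,
$\rho_s$ or $\inf\rho_0$.

\begin{lem}\label{energy}
Under \eqref{b1},
\begin{equation}\label{e1}
\sup_{[0,T]}\big(\|\sqrt\rho u\|_2^2+\|\rho-\rho_*\|_2^2
+\|P-p_*\|_2^2\big)+\int_0^TN\,dt\le CC_0 .
\end{equation}
\end{lem}

\begin{proof}
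Let
\begin{equation}\label{G}
G(\rho,s)=\rho\int_s^\rho\frac{P(\xi)-p_*}{\xi^2}\,d\xi .
\end{equation}
Since $\rho G_\rho-G=P-p_*$ and $\dot\rho_*=0$,
\begin{equation}\label{e2}
\frac d{dt}\int\Big(\frac12\rho|u|^2+G(\rho,\rho_*)\Big)
+\mu\|\na u\|_2^2+(\mu+\lambda)\|\dv u\|_2^2=0 .
\end{equation}
This identity also holds with any constant in $(0,\rho_m)$ in place of
$\rho_*$, and with any value of $p_*$.

For $s\in\cS$, the function $G(\cdot,s)$ is continuous on $[0,\hat\rho]$,
and $G(0,s)=p_*>0$. On this interval we therefore have
$|G|\le C|\rho-s|^2$ and $G+C\rho\ge C^{-1}$. Moreover,
$G\ge C^{-1}|\rho-s|^2$ when $|\rho-s|\le3d$. Thus
\[
G(\rho,\rho_*)\ge C^{-1}|\rho-\rho_*|^2-C\rho\,\mathbf 1_{\{\text{not good}\}} .
\]
The particles that are not good have constant total mass, which is at most
$\tilde\rho d^{-2}C_0$. So \eqref{e2} bounds the supremum in \eqref{e1}, and
also $\int_0^T\|\na u\|_2^2dt$. The bound for $N$ follows from \eqref{B3}.
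\end{proof}

The weighted estimates of Hoff \cite{Ho95}, in the form used in
\cite{HLX,LZZ}, do not need a monotone pressure once $\int N\,dt$ is small.
We state them without reference to $\rho_s$, since they will be used in all
three theorems. Put
\[
\sigma=\min\{1,t\},\qquad Z=\|\sqrt\rho\dot u\|_2^2,\qquad
\Phi=\|F\|_{W^{1,4}}+\|\omega\|_{W^{1,4}} .
\]
Note that $\Phi$ controls the $C^{1/4}$ norms of $F$ and $\omega$.

\begin{lem}\label{hoff}
There are $\epsilon_1,C>0$, depending only on $\mu,\lambda,m_*,\hat\rho,M$
and $\|P\|_{C^1([0,\hat\rho])}$, with the following property. Suppose that
\eqref{stand} holds on $[0,T]$, that $\|\na u_0\|_2^2\le M$, and that
$\int_0^TN\,dt\le\epsilon\le\epsilon_1$. Then
\begin{gather}
\sup_{[0,T]}(N+\sigma Z)+\int_0^T\big(Z+\sigma\|\na\dot u\|_2^2\big)dt\le C,
\label{h1}\\
N(t)\le C\int_{t-1}^tN\,ds\quad\text{and}\quad
\int_1^t\Phi^2ds\le C\epsilon\qquad(1\le t\le T),\label{h2}\\
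\int_{t_1}^{t_2}\Phi\,dt\le C\epsilon^{1/16}(1+t_2-t_1)
\qquad(0\le t_1<t_2\le T).\label{h3}
\end{gather}
\end{lem}

\begin{proof}
Multiply $\rho\dot u+\na q=Lu$ by $\dot u$ and integrate. The viscous term
satisfies
\[
\int Lu\cdot\dot u\le-\frac12\frac d{dt}
\big(\mu\|\na u\|_2^2+(\mu+\lambda)\|\dv u\|_2^2\big)+C\|\na u\|_3^3 .
\]
Since
$\dv\dot u=(\dv u)^{\displaystyle\cdot}+\partial_iu^j\partial_ju^i$,
\eqref{ode} gives
\[
\int q\dv\dot u\le\frac d{dt}\int q\dv u+C\|\na u\|_2^2,\qquad
\frac d{dt}\|q\|_2^2\le CN .
\]
For a large constant $C_1$, the function
\[
Y=\frac\mu2\|\na u\|_2^2+\frac{\mu+\lambda}2\|\dv u\|_2^2-\int q\dv u
+C_1\|q\|_2^2
\]
is comparable to $N$, and $Y'+Z\le CN+C\|\na u\|_3^3$. By \eqref{ell},
interpolation between $L^2$ and $L^6$, and $|q|\le C$,
\begin{equation}\label{h4}
\|\na u\|_3^3\le CN^{3/4}Z^{3/4}+CN,\qquad
\|\na u\|_4^4\le CN^{1/2}Z^{3/2}+CN .
\end{equation}
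Hence $Y'+\frac12Z\le C(1+Y^2)N$. In particular $(\arctan Y)'\le CN$, so
$Y\le Y(0)+1\le C$ if $\epsilon_1$ is small. It follows that
$Y'+\frac12Z\le CN$. This gives the first bound in \eqref{h2}, as well as
\begin{equation}\label{h5}
\int_0^TZ\,dt\le C,\qquad \int_0^T\sigma Z\,dt\le C\epsilon .
\end{equation}

Next apply $\partial_t+\dv(u\,\cdot)$ to the $j$th component of
\eqref{mom}, and test with $\dot u^j$. The viscous term becomes $L\dot u$
plus the divergence of a quadratic expression in $\na u$. The pressure term
becomes $\partial_j((P-K)\dv u)-\dv(P\partial_ju)$. Using \eqref{h4} and
$N\le C$, we obtain
\begin{equation}\label{h6}
Z'+\mu\|\na\dot u\|_2^2\le C\|\na u\|_4^4+C\|\na u\|_2^2\le CZ^2+CN .
\end{equation}
Multiply by $\sigma$ and by $\sigma^2$, and apply Gronwall's inequality with
\eqref{h5}. This proves \eqref{h1} and
$\int_0^T\sigma^2\|\na\dot u\|_2^2dt\le C\epsilon$.

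By \eqref{poin} and \eqref{ell},
$\Phi\le CZ^{1/8}\|\na\dot u\|_2^{3/4}\le C\|\na\dot u\|_2$, which completes
\eqref{h2}. Finally, \eqref{h5} gives
$\int_0^T\sigma^{1/2}Z\,dt\le C\epsilon^{1/2}$. By H\"older's inequality,
\[
\int_0^{\sigma(T)}\Phi\,dt\le C\int_0^{\sigma(T)}\sigma^{-7/16}
(\sigma^{1/2}Z)^{1/8}\big(\sigma\|\na\dot u\|_2^2\big)^{3/8}dt
\le C\epsilon^{1/16}.
\]
Together with \eqref{h2}, this proves \eqref{h3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
Lemmas \ref{energy} and \ref{hoff} give
\begin{equation}\label{err}
\int_{t_1}^{t_2}\big(|\bar P-p_*|+\|F\|_\infty\big)dt
\le CC_0^{1/16}(1+t_2-t_1).
\end{equation}
For small $C_0$, Lemma \ref{barrier} applies to \eqref{ode} with $p=p_*$. No
particle crosses $[\tilde\rho,\frac12(\tilde\rho+\hat\rho)]$ upward. For
$s\in\cS$, none crosses $[s+d,s+2d]$ upward or $[s-2d,s-d]$ downward. This
is \eqref{b2}.
\end{proof}

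\section{Time-dependent higher-order estimates}

The bounds just obtained prevent blow-up. The argument is the one in
\cite{HLXs} and \cite[Lemma 4.2]{LZZ}.

\begin{lem}\label{cont}
Let $T^*<\infty$. If the assumptions of Lemma \ref{hoff} hold for every
$T<T^*$, then the strong solution extends beyond $T^*$.
\end{lem}

\begin{proof}
Here $C$ may depend on $T^*$ and on the data. Since $Z(0)<\infty$,
\eqref{h5} and \eqref{h6} give
$\sup Z+\int_0^{T^*}\|\na\dot u\|_2^2dt\le C$. Moreover,
\[
\|\dv u\|_\infty+\|\omega\|_\infty\le C(1+\|\na\dot u\|_2),
\]
so $\rho$ has a positive lower bound. Equations \eqref{mass} and \eqref{mom}
yield
\[
\frac d{dt}\|\na\rho\|_6\le C\|\na u\|_\infty\|\na\rho\|_6+C\|\na^2u\|_6,
\qquad \|\na^2u\|_6\le C\big(\|\na\dot u\|_2+\|\na\rho\|_6\big).
\]
We use the Beale--Kato--Majda inequality (see \cite{HLXs}), in its periodic
form
\[
\|\na u\|_\infty\le C\big(\|\dv u\|_\infty+\|\omega\|_\infty\big)
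\ln(e+\|\na^2u\|_6)+C .
\]
Then $y=\ln(e+\|\na\rho\|_6)$ satisfies $y'\le C(1+\|\na\dot u\|_2^2)y$, so
$y$ is bounded. So is $\|u\|_{H^2}\le C(Z^{1/2}+\|\na\rho\|_2)$, and Lemma
\ref{local} applies.
\end{proof}

\section{Estimates on the length of trajectories}

This section contains the main new estimate. Let $p_*$ be a regular pressure
of either sign, and let $\hat\rho>\max P^{-1}(p_*)$. Denote by $\cS_\eta$
and $\cU_\eta$ the closed $\eta$-neighborhoods of $\cS$ and $\cU$. The set
$\Omega(t)$ below holds particles that remain in the spinodal phase forever.
It will be empty in the proof of Theorem \ref{thm1}.

\begin{pro}\label{length}
For each $\kappa>0$ there are $\eta,\epsilon_2,C>0$, depending only on
$\kappa,\mu,\lambda,P,p_*,m_*,\hat\rho$, such that $K>0$ on $\cS_\eta$,
$K<0$ on $\cU_\eta$, and the following holds. Let $(\rho,u)$ be a strong
solution on $[0,\infty)$ satisfying \eqref{stand}. Let $\Omega(t)$ be a
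measurable set moving with the flow, on which $\rho\in\cU_\eta$. Put
\[
D(t)=\{x\notin\Omega(t):\ \rho(x,t)\notin\cS_\eta\}.
\]
Assume that, for some $\epsilon\le\epsilon_2$,
\begin{equation}\label{a1}
\sum_{n\ge0}\sup_{[n,n+1]}N+\int_0^\infty\|F\|_\infty^2dt\le\epsilon,
\end{equation}
and that for all $t\ge0$,
\begin{equation}\label{a2}
|\bar P-p_*|^2\le\epsilon,\qquad |D(t)|\le\epsilon,\qquad
\Big|\int_{\T\setminus D(t)}\frac{dx}{K(\rho)}\Big|\ge\kappa .
\end{equation}
Then $\int_0^\infty\ell\,dt\le C\epsilon^{1/2}$.
\end{pro}

\begin{proof}
Fix an integer $T\ge1$. For functions of time, write
\[
[g]=\sum_{n=0}^{T-1}\|g\|_{L^2(n,n+1)}\ \ge\ \int_0^T|g|\,dt .
\]
A small number $\delta>0$ will be fixed in Step 3, and $\epsilon_2$ is
always taken small in terms of $\delta$. Constants $C$ are independent of
$\delta$ until then, while constants $C_\delta$ may depend on it. None
depends on $T$.

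\medskip\noindent\emph{Step 1. A modified compressibility.}
We replace $1/K$ by a function that is positive outside $\Omega(t)$ and
almost solves the continuity equation. Let $\chi_0$ be smooth and
nondecreasing, with $\chi_0=0$ on $(-\infty,0]$ and $\chi_0=1$ on
$[1,\infty)$. Set
\[
\eta=\delta e^{-1/\delta},\qquad
\chi(\rho)=\chi_0\Big(\delta\ln\frac{\delta}{\dist(\rho,\cS)}\Big),\qquad
\beta_0=\frac\chi K+(1-\chi)\delta .
\]
Then $\chi=1$ on $\cS_\eta$, $\chi=0$ outside $\cS_\delta$, and
$|\chi'|\dist(\rho,\cS)\le C\delta$. Since $|P-p_*|\le C\dist(\rho,\cS)$, for
small $\delta$ we have
\[
\delta\le\beta_0\le C,\qquad
|\beta_0-\rho\beta_0'|\,|P-p_*|\le C\delta\qquad\text{on }[0,\hat\rho].
\]
The second bound also holds for the function $1/K$ on $\cU_\eta$.

Define $\beta=\beta_0(\rho)$ outside $\Omega(t)$, and $\beta=1/K(\rho)$ in
$\Omega(t)$. Then $\beta K=1$ outside $D(t)$, and \eqref{a2} gives
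\begin{equation}\label{be1}
|\beta|\le C,\qquad \|1/\beta\|_2\le C,\qquad
\Big|\int\beta\Big|\ge\frac\kappa2 .
\end{equation}
Along each particle path, $\beta$ is a fixed function of $\rho$, so
$\dot\beta+\beta\dv u=(\beta-\rho\beta')\dv u$. Since
$\nu\dv u=(P-p_*)+(p_*-\bar P)+F$, we get
\begin{equation}\label{be2}
|\dot\beta+\beta\dv u|\le C\delta+C_\delta(\epsilon^{1/2}+\|F\|_\infty)
\le C\delta+C_\delta\|F\|_\infty^2 .
\end{equation}

\medskip\noindent\emph{Step 2. The pressure created in $D(t)$.}
Let $S=(1-\beta K)\dv u$, so that $|S|\le C|\dv u|\mathbf 1_{D(t)}$. Define
$\pi$ along particle paths by
\begin{equation}\label{pi}
\nu\beta\dot\pi+\pi=\nu S,\qquad \pi|_{t=0}=0 .
\end{equation}
Then $\pi=0$ in $\Omega(t)$, and $\delta\le\beta\le C$ elsewhere. For
$r=1,2$, the function $y_r=\int\beta|\pi|^r$ satisfies
\[
y_r'+\frac r\nu\|\pi\|_r^r\le
\big(C\delta+C_\delta\|F\|_\infty^2\big)\|\pi\|_r^r
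+r\|S\|_r\|\pi\|_r^{r-1}.
\]
For small $\delta$ this implies
$y_r'+C^{-1}y_r\le C_\delta\|F\|_\infty^2y_r+C\|S\|_r^r$. By \eqref{a1} and
Gronwall's inequality,
\[
\|\pi(t)\|_r^r\le C_\delta\int_0^te^{-(t-s)/C}\|S(s)\|_r^r\,ds .
\]
Using \eqref{pi} and $\|S\|_2^2\le CN$, we conclude that
\begin{equation}\label{pi2}
\big[\|\pi\|_1+\|\dot\pi\|_1\big]\le C_\delta\big[\|S\|_1\big],\qquad
\sum_{n\ge0}\sup_{[n,n+1]}\|\pi\|_2^2\le C_\delta\epsilon .
\end{equation}

\medskip\noindent\emph{Step 3. The acoustic remainder.}
We subtract the velocity driven by $\pi$. This is the decomposition used for
instance in \cite{SWZ}, applied here to a part of the pressure only. Let
\[
z=\nu^{-1}\B\pi,\qquad w=u-z,\qquad \Pi=P-\pi,\qquad
\tilde\Pi=\Pi-\bar\Pi .
\]
Then $Lz=\na\pi$ and $\nu\dv z=\pi-\bar\pi$. By \eqref{mom}, \eqref{ode} and
\eqref{pi},
\begin{equation}\label{sys}
\rho\dot w+\na\Pi=Lw-\rho\dot z,\qquad
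\beta\dot\Pi+\dv w=\bar\pi/\nu .
\end{equation}
On bounded time intervals, $\pi$ is bounded and $\dot\pi\in L^2_{x,t}$.
Hence $w\in L^2_tH^1$ and $w_t\in L^2_{x,t}$, which justifies the
computations below. Put
\[
W^2=\|\na w\|_2^2+\|\tilde\Pi\|_2^2,\qquad
R=\|\dot z\|_{6/5}+\|\pi\|_1+\|F\|_\infty\|\tilde\Pi\|_2 .
\]
By \eqref{B1}, $\|\dot z\|_{6/5}\le C(\|\dot\pi\|_1+N+\|\pi\|_2^2)$. Also
$\|\tilde\Pi\|_2^2\le2N+2\|\pi\|_2^2$. Thus \eqref{a1}, \eqref{pi2} and the
Cauchy--Schwarz inequality in $n$ give
\begin{equation}\label{R}
[R]\le C_\delta\big(\big[\|S\|_1\big]+\epsilon\big).
\end{equation}
Since $|\int\rho w|=|\int\rho z|\le C\|\pi\|_1$, \eqref{poin} gives
$\|w\|_6\le C(\|\na w\|_2+R)$.

Let $k(t)=\int\beta\Pi\big/\int\beta$. By \eqref{be1},
$\|\Pi-k\|_2\le C\|\tilde\Pi\|_2$. Consider
\[
\mathcal E=\frac12\int\big(\rho|w|^2+\beta(\Pi-k)^2\big).
\]
Test \eqref{sys} with $w$ and $\Pi-k$. The terms $\int(\Pi-k)\dv w$ cancel,
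and $k'$ drops out because $\int\beta(\Pi-k)=0$. By \eqref{be2},
\begin{align*}
\mathcal E'+\mu\|\na w\|_2^2
&\le-\int\rho\dot z\cdot w+\frac{\bar\pi}\nu\int(\Pi-k)
+\frac12\int(\dot\beta+\beta\dv u)(\Pi-k)^2\\
&\le CRW+C\delta W^2+C_\delta R^2 .
\end{align*}
Next, \eqref{be1} and \eqref{sys} give
$\|\dot\Pi\|_1\le C(\|\na w\|_2+R)$. As $\|\na u\|_2\le1$, Lemma \ref{bog}
with $g=\Pi$ and $h=-\rho\dot z$ yields
\[
\frac14\|\tilde\Pi\|_2^2\le\frac d{dt}\int\rho w\cdot\B\Pi
+C\big(\|\na w\|_2^2+R^2\big).
\]
Let $\mathcal L=\mathcal E-\vartheta\int\rho w\cdot\B\Pi$, where
$\vartheta>0$ is small and independent of $\delta$. We now fix $\delta$ so
small that the term $C\delta W^2$ is absorbed, and write $C$ for $C_\delta$
from here on. Then
\begin{equation}\label{L}
\mathcal L'+C^{-1}W^2\le CR^2,\qquad |\mathcal L|\le C(W^2+R^2),\qquad
|\mathcal L|\le C(N+\|\pi\|_2^2)\le C\epsilon .
\end{equation}

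The function $\mathcal L$ may be negative, because $\beta<0$ in
$\Omega(t)$. We therefore multiply the first inequality by the two-sided
weight $e^{-2\tau|t-n|}$, where $0\le n<T$, and integrate by parts. For a
small fixed $\tau>0$, the other two bounds in \eqref{L} give
\[
\int_0^Te^{-2\tau|t-n|}W^2dt\le C\int_0^Te^{-2\tau|t-n|}R^2dt
+C\epsilon\big(e^{-2\tau n}+e^{-2\tau(T-n)}\big).
\]
Taking square roots and summing over $n$, we get
$[W]\le C[R]+C\epsilon^{1/2}$.

Let $V=\|F\|_2+\ell$. We have $F=\nu\dv w-\tilde\Pi$, $\omega=\curl w$ and
$\dv u=\dv w+(\pi-\bar\pi)/\nu$. Hence $V\le C(W+R)$, and \eqref{R} gives
\begin{equation}\label{V}
[V]\le C\big[\|S\|_1\big]+C\epsilon^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 4. The source.}
Here the instability of the spinodal phase works in our favor. Take
$\varphi\in C^1$ with $0\le\varphi\le1$, equal to $1$ on $\cU_\eta$ and
supported in $\cU_{2\eta}$. On the latter set $K\le-C^{-1}$. Define
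\[
J(t)=\int_{\T\setminus\Omega(t)}\varphi(\rho)|q|\,dx .
\]
Outside $\Omega(t)$, the function $\varphi(\rho)$ vanishes off $D(t)$. In
particular $J\le C\epsilon$. Where $\rho\notin\cS_\eta\cup\cU_\eta$ we have
$|q|\ge C^{-1}$, and so $|q|\le Cq^2$. Since $\nu\dv u=q+F$ and
$|D(t)|\le\epsilon$,
\begin{equation}\label{S}
\|S\|_1\le C\big(J+N+\epsilon^{1/2}V\big).
\end{equation}
By \eqref{ode}, $\nu\dot q=-K(q+F)-\nu\bar P'$ and $|\bar P'|\le C\ell$.
Moreover,
\[
J'=\int_{\T\setminus\Omega(t)}\big(\varphi\,\dot q\operatorname{sgn}q
+(\varphi-\rho\varphi')|q|\dv u\big)dx .
\]
It follows that
\[
\Big|\nu J'-\int_{\T\setminus\Omega(t)}\varphi|K||q|\,dx\Big|
\le C\big(\epsilon^{1/2}V+N\big).
\]
The integral on the left is comparable to $J$. Integrating in time and using
$J(T)\le C\epsilon$, we bound first $\int_0^TJ\,dt$, and then
$\int_0^T|J'|\,dt$, by $C(\epsilon+\epsilon^{1/2}[V])$. Since
$\sup_{[n,n+1]}J\le\int_n^{n+1}(J+|J'|)dt$, the same bound holds for $[J]$.
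Now \eqref{V} and \eqref{S} give
\[
[V]\le C\epsilon^{1/2}[V]+C\epsilon^{1/2}.
\]
As $[V]$ is finite, $[V]\le C\epsilon^{1/2}$ if $\epsilon_2$ is small. We
finish by letting $T\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{thm1}--\ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Strong data.} Proposition \ref{boot} and continuity in time show that
\eqref{b2} holds on the whole interval of existence. By Lemmas \ref{energy}
and \ref{cont}, the solution is global.

Apply Proposition \ref{length} from time $1$ on, with
$\Omega(t)=\emptyset$ and $\kappa=(2\max_{[0,\hat\rho]}|K|)^{-1}$. Since
$|D(t)|\le\eta^{-2}\|\rho-\rho_*\|_2^2$, the bounds \eqref{e1} and
\eqref{h2} give \eqref{a1} and \eqref{a2} with $\epsilon=CC_0$. Also
$\int_0^1\ell\,dt\le CC_0^{1/2}$ by \eqref{e1}. Together with
$\|u\|_1\le C\ell$, this proves \eqref{est}.

\medskip\noindent\emph{General data.} Choose smooth data with
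$0<\rho_0^n\le\tilde\rho$ and $\int\rho_0^nu_0^n=0$, converging to
$(\rho_0,u_0)$ in $L^2\times H^1$. After replacing $M$ by $M+1$ and
decreasing $\ve$, all the estimates above hold uniformly for the
corresponding solutions. By \eqref{h1}, $u^n$ is bounded in
$L^\infty(0,\infty;H^1)$, and $u^n_t$ is bounded in
$L^2_{\rm loc}((0,\infty);L^{3/2})$. Along a subsequence, $u^n\to u$ in
$C_{\rm loc}((0,\infty);L^2)$ and $\rho^n\to\rho$ in
$C_{\rm loc}([0,\infty);H^{-1})$. The limit solves \eqref{mass}, and it is a
renormalized solution by \cite{DL}.

Strong convergence of $\rho^n$ follows by the argument of Lions and Feireisl
\cite{Li,Fe}, which is short for bounded densities. The functions
$\nu\dv u^n-P(\rho^n)$ are bounded in $L^2(0,t;H^1)$, by \eqref{ell} and
\eqref{h1}. Therefore
\begin{align*}
\int(\rho^n\ln\rho^n-\rho\ln\rho)(t)
&=-\int_0^t\!\!\int(\rho^n-\rho)\dv u^n\,ds+o(1)\\
&=-\frac1\nu\int_0^t\!\!\int(\rho^n-\rho)\big(P(\rho^n)-P(\rho)\big)ds+o(1).
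\end{align*}
On $[0,\hat\rho]$, the function $P$ is Lipschitz and
$s\ln s-s^2/(2\hat\rho)$ is convex. Hence
$y(t)=\limsup_n\|\rho^n(t)-\rho(t)\|_2^2$ satisfies
$y(t)\le C\int_0^ty\,ds$, and so $y=0$.

For $t>0$, the functions $F^n(t)$ and $\omega^n(t)$ are bounded in $H^1$. It
follows that $u^n(t)\to u(t)$ in $H^1$. Thus $(\rho,u)$ is a weak solution.
By dominated convergence and Fatou's lemma, it inherits \eqref{est},
\eqref{B3}, \eqref{mix1}, \eqref{mix2}, the bound $\int_0^\infty N\,dt\le
CC_0$, the first bound in \eqref{h2}, and \eqref{e2} with a constant in
place of $\rho_*$.

\medskip\noindent\emph{Statements {\rm(ii)} and {\rm(iii)}.} By \eqref{h2},
$N(t)\to0$. Lemma \ref{mix} then gives $\rho(t)\to\rho_\infty$ in $L^1$, and
so in every $L^r$ with $r<\infty$. Since $\|q\|_2\to0$, the function
$P(\rho_\infty)$ is constant. This proves (ii). Taking $t_1=0$ in
\eqref{mix1} and \eqref{mix2}, we obtain (iii) with
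\[
\varpi(s)=C\inf_{0<r<1/4,\ g\in C^1}\Big(\frac{s^{1/2}}r+\|\rho_s-g\|_1
+r^{1/2}\|\na g\|_\infty+\frac1{|\ln r|}\Big).
\]

\medskip\noindent\emph{Statement {\rm(iv)}.} We may assume that $d_0$ is
small. Let $I_j$ be the components of $[0,\hat\rho]\setminus\cU$. Each
contains exactly one point $s_j$ of $\cS$. For $p$ near $p_*$, let $s_j(p)$
be the root of $P=p$ near $s_j$.

By \eqref{err} and Lemma \ref{barrier}, a particle of the $n$th
approximation that starts at distance at least $d_0/2$ from $\cU$ stays at
distance at least $d_0/4$ from $\cU$. It therefore stays in the same $I_j$.
The mass of the other particles tends to zero as $n\to\infty$. Hence
$\dist(\rho,\cU)\ge d_0/4$ a.e., and the masses
$m_j=\int\rho\mathbf 1_{\{\rho\in I_j\}}$ are constant in time. In
particular, $\rho_\infty$ takes only the values $s_j(p_\infty)$, and
\begin{equation}\label{pinf}
\sum_jm_j/s_j(p_\infty)=1 .
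\end{equation}

For $\rho\in I_j$ with $\dist(\rho,\cU)\ge d_0/4$, and $p$ near $p_*$, the
ratio $(P(\rho)-p)/(\rho-s_j(p))$ lies between two positive constants. Thus
\[
\Big|1-\sum_j\frac{m_j}{s_j(\bar P)}\Big|
=\Big|\sum_j\int_{\{\rho\in I_j\}}\Big(1-\frac{\rho}{s_j(\bar P)}\Big)dx\Big|
\le C\|q\|_2 .
\]
Since $s_j'(p)>0$, comparison with \eqref{pinf} gives
$|\bar P-p_\infty|\le C\|q\|_2$. Consider
\[
E(t)=\frac12\int\rho|u|^2+\sum_j\int_{\{\rho\in I_j\}}
\rho\int_{s_j(p_\infty)}^\rho\frac{P(\xi)-p_\infty}{\xi^2}\,d\xi\,dx .
\]
It is comparable to $\|\sqrt\rho u\|_2^2+\|P-p_\infty\|_2^2$, so $E\le CN$.
Because the $m_j$ are constant, $E$ differs from the energy in \eqref{e2} by
a constant. Then \eqref{e2} and \eqref{B3} give
\[
\int_t^\infty N\,ds\le CE(t)\le CN(t).
\]
So $\int_t^\infty N\,ds$ decays exponentially. By \eqref{h2}, so does $N$,
and (iv) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
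Choose $\xi\in\cU$ such that $A=\{\rho_s=\xi\}$ has positive measure, and
$d>0$ such that $P'<0$ on $[\xi-2d,\xi+2d]\subset(0,\tilde\rho)$. Fix
$\hat\rho\in(\tilde\rho,\rho_m)$. Consider a strong solution with $u_0=0$
and $\rho_0\le\tilde\rho$, and suppose that
\begin{equation}\label{close}
\|\rho(t)-\rho_s\|_1\le\ve_0\quad\text{as long as it exists.}
\end{equation}

While $\rho\le\hat\rho$, we have $|\bar P-p_*|\le C\ve_0$. The function
$G(\cdot,\xi)$ is uniformly continuous on $[0,\hat\rho]$. So \eqref{e2} and
\eqref{B3} bound $\int N\,dt$ by a quantity that tends to zero with $\ve_0$.
For small $\ve_0$, Lemmas \ref{hoff}, \ref{barrier} and \ref{cont} show that
$\rho\le\frac12(\tilde\rho+\hat\rho)$ persists, that the solution is global,
and that \eqref{h3} holds. They also show that a particle with
$|\rho-\xi|\ge2d$ at some time has $|\rho-\xi|>d$ at all later times.

Take two particles with initial densities $\xi\pm\tau$, where $0<\tau<d$,
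and initial positions $x$ and $x+h$. Denote the density and the flux along
their paths by $\rho_\pm$ and $F_\pm$. While both densities lie in
$[\xi-2d,\xi+2d]$, the function $y=\ln(\rho_+/\rho_-)$ satisfies
\[
\nu y'=c(t)y-(F_+-F_-),\qquad c(t)\ge c_0>0,
\]
by \eqref{ode}. Choose $T=T(\tau)$ with
$\frac12y(0)e^{c_0T/\nu}>\ln\frac{\xi+2d}{\xi-2d}$.

By \eqref{h3} and \eqref{ker}, the log-Lipschitz norm of $u$ is bounded in
$L^1(0,T)$, independently of the data. Hence the flow has a uniform modulus
of continuity on $[0,T]$. Also, $F$ is bounded in $L^1(0,T;C^{1/4})$. So
there is $h_0(\tau)>0$ such that $\int_0^T|F_+-F_-|\,dt\le\nu y(0)/2$
whenever $|h|\le h_0(\tau)$. Then $y(t)\ge\frac12y(0)e^{c_0t/\nu}$ until one
of the two particles leaves $[\xi-2d,\xi+2d]$. This must happen before time
$T$.

Now take $h=(1/(2n),0,0)$ with $n$ large, and cut $\T$ into slabs of width
$|h|$. The part of $A\cap(A-h)$ lying in alternate slabs has measure tending
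to $|A|/2$. So $A$ contains disjoint compact sets $A_+$ and $A_-=A_++h$ of
measure at least $|A|/3$. Choose a smooth $\rho_0\in(0,\tilde\rho]$, equal
to $\xi\pm\tau$ on $A_\pm$, with $\|\rho_0-\rho_s\|_2\le2\tau$.

If \eqref{close} held, one particle of each pair $(x,x+h)$, $x\in A_+$,
would have left by time $T$. The mass of the set $\{|\rho(T)-\xi|\le d\}$
would then be at most $\frac23\xi|A|+C\tau$. But \eqref{close} says that
this mass is at least $\xi|A|-C\ve_0$. If $\ve_0$ is fixed small enough,
this is a contradiction for every small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) By \eqref{e2} and \eqref{B3}, $\int_0^\infty N\,dt<\infty$. So Lemma
\ref{hoff} applies from some large time $t_0$ with $N(t_0)\le1$. It gives
\begin{equation}\label{tail}
\sum_{n\ge t_0+1}\sup_{[n,n+1]}N+\int_{t_0+1}^\infty\|F\|_\infty^2dt<\infty .
\end{equation}
In particular $N\to0$. To show that $\bar P$ converges, we adapt the
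one-dimensional argument of \cite{AB,NP}; see also \cite{BS,PP}.

Suppose that $\bar P$ has no limit. Then its limit points fill some interval
$[p_1,p_2]$ of regular pressures, with $p_1<p_2$. The set
$P^{-1}([p_1,p_2])$ is a disjoint union of at most three compact intervals
$I_j$. Let $e_j$ be the sign of $P'$ on $I_j$, and let
$v_j(p)=1/(P|_{I_j})^{-1}(p)$. For $\psi\in C_c^\infty(p_1,p_2)$, put
$h_\psi(\rho)=\int_0^\rho\psi(P(\xi))\xi^{-2}d\xi$. Then
\[
\Big|\frac d{dt}\int\rho h_\psi(\rho)\Big|
=\Big|\int\big(\psi(P)-\psi(\bar P)\big)\dv u\Big|\le CN,
\]
so $\int\rho h_\psi(\rho)$ has a limit.

For $i=1,2$, choose times tending to infinity along which $\bar P\to p_i$
and the distribution of $\rho$ under $\rho\,dx$ converges to a measure
$\mathfrak m_i$. This measure is carried by $P^{-1}(p_i)$ and has total mass
$\int\rho_0$. At a point $s\in P^{-1}(p_i)$,
\[
h_\psi(s)=-\sum_{I_j\subset(0,s]}e_j\int_{p_1}^{p_2}\psi v_j'\,dp .
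\]
Since $\int h_\psi\,d\mathfrak m_1=\int h_\psi\,d\mathfrak m_2$ for every
$\psi$, we obtain
\begin{equation}\label{dep}
\sum_j\alpha_jv_j'=0\ \text{ on }(p_1,p_2),\qquad
\alpha_j=e_j\,(\mathfrak m_2-\mathfrak m_1)(\{s\ge\max I_j\}).
\end{equation}
The sum $\sum_{I_j\subset(0,s]}e_j$ counts, with signs, the crossings of
$[p_1,p_2]$ by $P$ on $(0,s]$. It is constant on each of the sets
$P^{-1}(p_1)$ and $P^{-1}(p_2)$, and it is larger by one on the second.
Hence $\sum_j\alpha_j=\int\rho_0>0$.

The functions $v_j$ are among the three roots of
\[
pv^3-(pb+\theta)v^2+av-ab=0 .
\]
Give the coefficient $\alpha_j=0$ to any remaining root. The three roots are
the branches of the inverse of the rational function
$\theta/(v-b)-a/v^2$. Analytic continuation therefore permutes them
transitively. Summing \eqref{dep} over the resulting group of permutations
gives $(v_1+v_2+v_3)'=0$. This is false, because $v_1+v_2+v_3=b+\theta/p$.
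Thus $\bar P$ has a limit $p_\infty$.

Now use \eqref{ode} with $p=p_\infty$. By \eqref{tail} and Lemma
\ref{barrier}, the density of a particle cannot cross an interval free of
roots of $P=p_\infty$ infinitely often in both directions. So it converges.
If its limit is positive, integration of \eqref{ode} over $[t,t+1]$ shows
that the limit is a root. Let $X(x,t)$ be the path starting at $x$. Since
$\int\rho_0(x)/\rho(X(x,t),t)\,dx=1$, Fatou's lemma shows that the limit is
positive for almost every $x$.

\medskip
(ii) Take $p_*=p_\infty$, and let $2\kappa$ be the absolute value of the sum
in \eqref{nondeg}. Choose $\hat\rho<1/b$ larger than $\sup\rho$ and than all
the roots, and let $\eta,\epsilon_2$ be given by Proposition \ref{length}.
For a large integer $t_1$, let $\Omega(t)$ consist of the particles with
$\rho\in\cU_\eta$ at all times $t\ge t_1$.

For $t\ge t_1$, almost every particle in $D(t)$ has its density at distance
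more than $\eta$ from its limit at some time after $t_1$. The mass of such
particles tends to zero as $t_1\to\infty$. By \eqref{low}, so does
$\sup_{t\ge t_1}|D(t)|$. Passing to Lagrangian coordinates, we see in the
same way that $\int_{\T\setminus D(t)}K^{-1}dx$ tends to the sum in
\eqref{nondeg} as $t_1\to\infty$, uniformly in $t\ge t_1$.

Together with \eqref{tail}, this verifies \eqref{a1} and \eqref{a2} on
$[t_1,\infty)$ for large $t_1$. So $\ell\in L^1(0,\infty)$, and Lemma
\ref{mix} gives \eqref{conv}.

\medskip
(iii) Fix $\hat\rho\in(\tilde\rho,1/b)$, and put $p_c=a/(27b^2)$. At
$\theta=\theta_c$,
\[
P(\rho)-p_c=\frac{ab(\rho-\rho_c)^3}{1-b\rho}.
\]
Define $G$ by \eqref{G} with $p_*=p_c$. For $|\theta-\theta_c|\le\ve$ and
$0\le\rho\le\hat\rho$, it follows that
\[
C^{-1}|\rho-\rho_c|^4-C\ve\le G(\rho,\rho_c)\le C|\rho-\rho_c|^2+C\ve ,
\]
with $C$ independent of $\theta$. As long as $\rho\le\hat\rho$, \eqref{e2}
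and \eqref{B3} therefore give
\[
|\bar P-p_c|\le C\ve^{1/4},\qquad \int N\,dt\le C\ve^{1/2}.
\]
The constants in Lemma \ref{hoff} are uniform for $\theta$ near $\theta_c$,
and so is the positive lower bound for $P-p_c$ on $[\tilde\rho,\hat\rho]$.
For small $\ve$, Lemma \ref{barrier} improves the bound on the density to
$\rho\le\frac12(\tilde\rho+\hat\rho)$. By continuity this bound persists,
and Lemma \ref{cont} shows that the solution is global.
\end{proof}

\end{document}
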